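\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,algorithm,algorithmic}
\numberwithin{equation}{section}
\numberwithin{algorithm}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\Om{\Omega}
\def\cT{\mathcal T}
\def\K{\mathcal K}
\def\F{\mathcal F}
\def\dist{\operatorname{dist}}

\begin{document}
\title{Convex Adaptive Reconstruction with Guaranteed Error Bounds for Electrical Impedance Tomography with a Two-Valued Conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that recovering a conductivity with two known values from boundary measurements is a convex problem. The inclusion is replaced by a volume fraction, and the data are required to lie between the responses of the arithmetic and the harmonic mean of the two materials. For exact data on an arbitrarily small boundary patch, the true inclusion is the only point of this convex set. This holds in every dimension $d\ge2$ and for all Lipschitz inclusions, however they are nested. We then give an adaptive finite element method whose estimator is a guaranteed upper bound for the volume of the symmetric difference between the computed and the true inclusion. The method needs no initial guess, and it meets any given tolerance once the noise and the electrode width are small enough. For inclusions without cavities we prove a logarithmic rate. Every exponent below one is attained for $C^1$ interfaces, and no exponent above one is possible uniformly.
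\end{abstract}

\section{Introduction}

Electrical impedance tomography (EIT) seeks the conductivity of a body from currents and voltages recorded on its surface. Often the body consists of two known materials. The conductivity is then
\[
 \sigma^\dag=c_0+(c_1-c_0)\chi_E,\qquad 0<c_0<c_1,
\]
and the unknown is the set $E$. The usual approach minimizes a least-squares misfit plus a perimeter or phase-field penalty. Jin and Xu \cite{JX} combined a Modica--Mortola penalty with an adaptive finite element method (AFEM), and proved that a subsequence of the discrete solutions converges to a solution of the first-order optimality system.

Results of this type leave two basic questions open. Does the computation approach the true inclusion? And can one tell from the data how far away it is? The functional is not convex, so stationarity says little about the distance to $\sigma^\dag$, and the residual estimators do not measure that distance. In three dimensions even global minimizers are not covered by the general uniqueness theory. Their limits are only known to be bounded and of bounded variation (BV), and uniqueness in Calder\'on's problem fails both in $L^\infty$ \cite{OAI} and in BV \cite{CJLT}.

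In this work we answer both questions. For a volume fraction $0\le\theta\le1$, let $\sigma^+_\theta$ and $\sigma^-_\theta$ be the weighted arithmetic and harmonic means of $c_0$ and $c_1$. With $R(\sigma)$ the current-to-voltage map, we study the two inequalities
\begin{equation}\label{eq:intro}
 R(\sigma^+_\theta)\le R(\sigma^\dag)\le R(\sigma^-_\theta).
\end{equation}
Both are convex constraints on $\theta$. The main contributions are the following.
\begin{itemize}
\item[(i)] The only solution of \eqref{eq:intro} is $\theta=\chi_E$, and this is stable under noise and finitely many electrodes (Theorem \ref{thm:exact}). The result covers the whole admissible class of \cite{JX}. It also allows touching components, cusps and infinite nesting.
\item[(ii)] An AFEM based on semidefinite programs computes sets $E_k$ and numbers $\eta_k$ with $|E_k\triangle E|\le\eta_k$ at every step, for every measurable $E$. In the limit, $\eta_k$ is at most three times the stability modulus in (i) (Theorem \ref{thm:afem}).
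\item[(iii)] For Lipschitz inclusions without cavities this modulus is logarithmic. For $C^1$ interfaces its exponent is arbitrarily close to the best uniform one (Theorem \ref{thm:rate} and Proposition \ref{prop:lower}).
\end{itemize}

We close the introduction with the related literature. That the Dirichlet and Thomson principles give convex constraints on the conductivity and on the resistivity was observed by Berryman and Kohn \cite{BK}. The two means appear in the relaxed functional of Kohn and Vogelius \cite{KV}. The energy inequalities in Lemma \ref{lem:dom} are those of \cite{KSS,Ike}. They underlie the size estimates \cite{ARS,KKM}, which bound the volume of an inclusion but do not locate it. Uniqueness for an inclusion with connected complement is due to Isakov \cite{Isa}, and logarithmic stability among $C^{1,\alpha}$ inclusions to Alessandrini and Di Cristo \cite{AD}.

The closest works use monotonicity and the localized potentials of Gebauer \cite{Geb}, whose duality argument we adapt in Lemma \ref{lem:transfer}. The tests of \cite{TR,HU} find the outer shape of an inclusion, and Harrach and Minh \cite{HM} compute it on a pixel partition by convex minimization. Garde \cite{Gar} recovers separated nested layers one after another by successive tests; our proof of (i) also proceeds from the outside in. Exact convex programs are known for finitely many conductivity values on a \emph{known} partition \cite{Har,ZZH}, and convexification by Carleman weights treats an approximate model for smooth conductivities \cite{KLZ}. To our knowledge, it is new that one convex problem determines an unknown interface of arbitrary topology, and that the reconstruction error has a computable bound which needs no regularity assumption and tends to zero.

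Section \ref{sec:convex} states the convex formulation, and Section \ref{sec:alg} the algorithm. Section \ref{sec:disc} discusses consequences and limitations, and Section \ref{sec:proof} contains the proofs. We write $(\cdot,\cdot)$ for the $L^2(\Om)$ inner product and $E^c=\Om\setminus E$. The positive constants $C$ and $c$ may change from line to line, but never depend on the noise level or the mesh. Outside Sections \ref{sec:alg}, \ref{sec:disc} and \ref{sec:pfafem}, they do not depend on the electrode width either.

\section{Convex approach}\label{sec:convex}

\subsection{Complete electrode model}

Let $\Om\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz polyhedron, and let $\Gamma$ be an open $(d-1)$-dimensional disc inside one of its faces. The electrodes $e_1,\dots,e_L$ are disjoint open subsets of $\partial\Om$, with contact impedances $z_l$. Fix $\gamma_0>0$. The array has \emph{width} $h\in(0,1]$ if
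\begin{equation}\label{eq:array}
 \operatorname{diam}e_l\le h,\quad |e_l|\ge\gamma_0h^{d-1},\quad z_l\ge\gamma_0\quad\text{for all }l,\qquad
 \sup_{x\in\Gamma}\dist\Big(x,\bigcup_le_l\Big)\le h .
\end{equation}
Let $\bar v_l$ be the mean of $v$ over $e_l$. For currents $I\in\mathbb R^L$ with $\sum_lI_l=0$, put $|I|^2=\sum_lI_l^2/|e_l|$ and
\[
 b(u,v)=\sum_lz_l^{-1}\int_{e_l}(u-\bar u_l)(v-\bar v_l),\qquad
 a_\sigma(u,v)=(\sigma\nabla u,\nabla v)+b(u,v),\qquad
 \ell_I(v)=\sum_lI_l\bar v_l .
\]
In the complete electrode model \cite{SCI}, the electrode voltages are $U_l=\bar u_l+z_lI_l/|e_l|$, where $u\in H^1(\Om)/\mathbb R$ solves $a_\sigma(u,v)=\ell_I(v)$ for all $v\in H^1(\Om)$. Subtracting the known term $\sum_lz_lI_l^2/|e_l|$ from $\sum_lI_lU_l$ leaves the quadratic form
\begin{equation}\label{eq:R}
 R(\sigma)[I]=\ell_I(u)=\max_{v\in H^1(\Om)}\big(2\ell_I(v)-a_\sigma(v,v)\big).
\end{equation}
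It is nonincreasing in $\sigma$. Inequalities between forms are understood for all $I$, a scalar $\delta$ stands for the form $\delta|I|^2$, and $\|\cdot\|$ is the corresponding operator norm. The data are a form $R^\delta$ with
\begin{equation}\label{eq:noise}
 \|R^\delta-R(\sigma^\dag)\|\le\delta .
\end{equation}

We let $h=0$ denote the continuum model. There $I$ is a function $g$ in $L^2_\diamond(\Gamma)$, the mean-free subspace of $L^2(\Gamma)$, and $b=0$, $\ell_g(v)=\int_\Gamma gv$, $|g|=\|g\|_{L^2(\Gamma)}$. Then $R(\sigma)$ is the local Neumann-to-Dirichlet map.

\subsection{Convex reconstruction}

Let $D\subset\overline\Om$ be a known closed set containing $E$. The choice $D=\overline\Om$ is allowed. Let $\Theta$ be the set of measurable $\theta:\Om\to[0,1]$ that vanish outside $D$, and put
\[
 \sigma_\theta^+=(1-\theta)c_0+\theta c_1,\qquad \frac1{\sigma_\theta^-}=\frac{1-\theta}{c_0}+\frac\theta{c_1}.
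\]
The proposed formulation is to find any point of
\begin{equation}\label{eq:K}
 \K=\big\{\theta\in\Theta:\ R(\sigma_\theta^+)\le R^\delta+\delta,\ \ R(\sigma_\theta^-)\ge R^\delta-\delta\big\}.
\end{equation}

\begin{lemma}\label{lem:convex}
For each $I$, $R(\sigma_\theta^+)[I]$ is convex and $R(\sigma_\theta^-)[I]$ is concave in $\theta$. The set $\K$ is convex and contains $\chi_E$.
\end{lemma}
\begin{proof}
By \eqref{eq:R}, the first function is a maximum of affine functions of $\theta$. The second is the maximum over $v$ of a function that is jointly concave in $(v,\theta)$, because $|\xi|^2/\rho$ is convex in $(\xi,\rho)$ for $\rho>0$. Both means equal $\sigma^\dag$ when $\theta=\chi_E$.
\end{proof}

We measure the size of $\K$ by the nondecreasing function
\[
 \omega_E(t)=\sup\|\theta-\chi_E\|_{L^1(\Om)},\qquad t\ge0.
\]
The supremum runs over all arrays and noise levels with $\delta+h\le t$, all data satisfying \eqref{eq:noise}, and all $\theta\in\K$.

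Below, $B_\Gamma$ denotes a ball centered on $\Gamma$, so small that $B_\Gamma\cap\Om$ is a half ball and $B_\Gamma\cap\partial\Om\subset\Gamma$.

\begin{definition}
A measurable set $E\subset\Om$ is \emph{peelable} if $\chi_E$ is a.e.\ constant on some $B_\Gamma\cap\Om$ and the following holds. For every open $U$ with $B_\Gamma\cap\Om\subset U\subset\Om$ and $|\Om\setminus U|>0$, there is a ball $Q\subset\Om$ centered on $\partial U$ such that $\chi_E$ is a.e.\ constant on $Q\setminus U$.
\end{definition}

The next lemma, proved in Appendix \ref{app:peel}, shows that this class is large.

\begin{lemma}\label{lem:peel}
A set $E$ with $\overline E\subset\Om$ is peelable in each of the following cases.
\begin{itemize}
\item[(a)] There is a closed null set $Z$ with $\Om\setminus Z$ connected such that, near each point of $\partial E\setminus Z$, the set $E$ is one side of the graph of a continuous function.
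\item[(b)] $E$ is compact and $\Om\setminus E$ is connected.
\end{itemize}
\end{lemma}

Case (a) contains all Lipschitz open sets and all finite unions of simplices, without any connectedness assumption. The first main result states that the relaxation \eqref{eq:K} is exact.

\begin{theorem}\label{thm:exact}
If $E$ is peelable, then $\omega_E(t)\to0$ as $t\to0$. In particular, $\K=\{\chi_E\}$ for exact continuum data.
\end{theorem}

\begin{theorem}\label{thm:rate}
Let $D\subset\Om$ be compact, and let $E\subset D$ be a nonempty Lipschitz open set with $\Om\setminus\overline E$ connected. Then there is $\gamma>0$ such that
\[
 \omega_E(t)\le C|\log t|^{-\gamma},\qquad 0<t\le1/2 .
\]
If $\partial E$ is $C^1$, or if every component of $E$ is convex, this holds for every $\gamma<1$, with $C$ depending on $\gamma$.
\end{theorem}

No regularity is imposed on the competitors $\theta$. Still, no method can achieve an exponent $\gamma>1$ uniformly on a $C^1$ neighborhood of a ball. This follows from an example in the spirit of \cite{DR}, proved in Appendix \ref{app:lower}.

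\begin{proposition}\label{prop:lower}
Let $D$ have interior points. There are smooth inclusions $E_n,E_n'\subset D$, converging in $C^1$ to a ball, whose conductivities satisfy, for every array and in the continuum model,
\[
 |E_n\triangle E_n'|\ge\frac c{n\log n},\qquad \|R(\sigma_n)-R(\sigma_n')\|\le Ce^{-cn}.
\]
\end{proposition}

\section{Adaptive algorithm}\label{sec:alg}

In this section $d\in\{2,3\}$, and the array and the data are fixed. Let $\cT_0$ be a conforming simplicial mesh that resolves $D$ and the electrodes. All meshes $\cT$ below are conforming, uniformly shape regular refinements of $\cT_0$ by bisection. We write $h_T=|T|^{1/d}$ for an element $T$, $h_F$ for the diameter of a face $F$, and $\Theta_\cT$ for the piecewise constant functions in $\Theta$.

The two means require two different elements. Let $V_\cT^+$ be the continuous piecewise linear functions. Let $V_\cT^-$ be the Crouzeix--Raviart space, that is, the piecewise linear functions whose jumps have zero mean on every interior face. Denote by $\nabla_\cT$ the elementwise gradient, and by $\Pi$ the facewise mean on $\partial\Om$. For $\theta\in\Theta_\cT$ put
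\begin{gather*}
 a^+_\theta(v,w)=(\sigma^+_\theta\nabla v,\nabla w)+b(v,w),\qquad
 a^-_\theta(v,w)=(\sigma^-_\theta\nabla_\cT v,\nabla_\cT w)+b(\Pi v,\Pi w),\\
 R^\pm_\cT(\theta)[I]=\max_{v\in V^\pm_\cT}\big(2\ell_I(v)-a^\pm_\theta(v,v)\big),\\
 \K_\cT=\big\{\theta\in\Theta_\cT:\ R^+_\cT(\theta)\le R^\delta+\delta,\ \ R^-_\cT(\theta)\ge R^\delta-\delta\big\}.
\end{gather*}
The set $\K_\cT$ is compact, and it is convex by the proof of Lemma \ref{lem:convex}. The choice of spaces ensures that discretization never excludes the truth.

\begin{lemma}\label{lem:outer}
If $\theta\in\K$, then its elementwise mean $\theta_\cT$ belongs to $\K_\cT$.
\end{lemma}
\begin{proof}
For $v\in V^+_\cT$ the gradient is piecewise constant, so $a^+_{\theta_\cT}(v,v)=a_{\sigma^+_\theta}(v,v)$. Hence $R^+_\cT(\theta_\cT)\le R(\sigma_\theta^+)$.

For $v\in H^1(\Om)$, let $w\in V^-_\cT$ have the same face means. Then $\ell_I(w)=\ell_I(v)$ and $b(\Pi w,\Pi w)\le b(v,v)$. On each $T$, $\nabla w$ is the mean of $\nabla v$, and $1/\sigma^-_{\theta_\cT}$ is the mean of $1/\sigma^-_\theta$. The Cauchy--Schwarz inequality gives $\int_T\sigma^-_{\theta_\cT}|\nabla w|^2\le\int_T\sigma^-_\theta|\nabla v|^2$. Hence $R^-_\cT(\theta_\cT)\ge R(\sigma^-_\theta)$.
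\end{proof}

Both constraints are linear matrix inequalities in $\theta$. The first says that $a_\theta^+(v,v)-2\ell_I(v)+(R^\delta+\delta)[I]\ge0$ for all $(v,I)$. By finite-dimensional duality, the second says that
\[
 \int_\Om\frac{|j|^2}{\sigma^-_\theta}+\sum_lz_l\int_{e_l}y^2\ge(R^\delta-\delta)[I]
\]
for all $(j,y,I)$, with $j$ and $y$ piecewise constant, such that $(j,\nabla_\cT v)+\sum_l\int_{e_l}y(\Pi v-\bar v_l)=\ell_I(v)$ on $V^-_\cT$. Moreover, for any set $A$,
\begin{equation}\label{eq:affine}
 \|\theta-\chi_A\|_{L^1(\Om)}=|A|+\int_\Om\theta\,(1-2\chi_A)
\end{equation}
is affine in $\theta\in\Theta$. Maximizing this distance over $\K_\cT$ is therefore a semidefinite program.

Next we define the refinement indicators. For $\theta\in\Theta_\cT$ and a current $I$, let $u^\pm$ be the maximizers defining $R^\pm_\cT(\theta)[I]$. With $[\cdot]$ the jump and $n$ a unit normal, outward on $\partial\Om$, set
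\[
 J_F^+=\begin{cases}[\sigma_\theta^+\nabla u^+\cdot n],&F\text{ interior},\\
 \sigma_\theta^+\nabla u^+\cdot n+(u^+-\bar u_l^+)/z_l-I_l/|e_l|,&F\subset\overline{e_l},\\
 \sigma_\theta^+\nabla u^+\cdot n,&\text{otherwise},\end{cases}
 \qquad
 J_F^-=\begin{cases}[u^-],&F\text{ interior},\\u^--\Pi u^-,&F\subset\partial\Om.\end{cases}
\]
The residual $J_F^+$ is the one used in \cite{JX}. Summing over a fixed basis of currents, put
\[
 \xi^2(\theta,T)=\sum_I\sum_{F\subset\partial T}\Big(h_F^3\|J_F^+\|_{L^2(F)}^2+h_F\|J_F^-\|^2_{L^2(F)}\Big).
\]
In Algorithm \ref{alg}, the subscript $k$ refers to the mesh $\cT_k$.

\begin{algorithm}
\caption{Convex AFEM with a guaranteed error bound.}\label{alg}
\begin{algorithmic}[1]
\FOR{$k=0,1,2,\dots$}
\STATE (\texttt{SOLVE}) Find any $\theta_k\in\K_k$, and set $E_k=\{\theta_k>1/2\}$.
\STATE (\texttt{ESTIMATE}) Compute $\eta_k=\max_{\theta\in\K_k}\|\theta-\chi_{E_k}\|_{L^1(\Om)}$ and a maximizer $\vartheta_k$. Set $\xi_k^2(T)=\xi^2(\theta_k,T)+\xi^2(\vartheta_k,T)$.
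\STATE (\texttt{MARK}) Mark any set of elements that contains one with the largest $\xi_k(T)$.
\STATE (\texttt{REFINE}) Bisect each marked element at least once to obtain $\cT_{k+1}$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:afem}
For every measurable $E\subset D$ and all data satisfying \eqref{eq:noise}, Algorithm \ref{alg} is well defined, and
\[
 |E_k\triangle E|\le\eta_k\quad\text{for all }k,\qquad \limsup_{k\to\infty}\eta_k\le3\,\omega_E(\delta+h).
\]
\end{theorem}

Thus the stopping test $\eta_k\le\mathrm{TOL}$ certifies the accuracy of $E_k$. If $E$ is peelable and $\delta+h$ is small enough, Theorem \ref{thm:exact} shows that the test is met after finitely many steps.

\section{Consequences and discussions}\label{sec:disc}

The first consequence concerns the nonconvex least-squares methods.

\begin{corollary}\label{cor:ls}
Let $c_0\le\sigma\le c_1$ be measurable, with $\sigma=c_0$ outside $D$. If $\|R(\sigma)-R^\delta\|\le\delta'$ and $\delta'\ge\delta$, then
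\[
 \|\sigma-\sigma^\dag\|_{L^1(\Om)}\le(c_1-c_0)\,\omega_E(\delta'+h).
\]
\end{corollary}
\begin{proof}
Write $\sigma=\sigma_\theta^+$. Since $\sigma_\theta^-\le\sigma$, we have $R(\sigma_\theta^-)\ge R(\sigma)$. So $\theta\in\K$ at the noise level $\delta'$.
\end{proof}

For peelable $E$, any box-constrained reconstructions therefore converge to $\sigma^\dag$ when their residuals and $\delta+h$ tend to zero, whatever penalty is used. The nonuniqueness in \cite{OAI,CJLT} cannot occur at such a conductivity within these bounds.

The second consequence is that a change of misfit removes all spurious stationary points of the phase-field method when $\alpha/\varepsilon$ is small. Fix an array and data, and let $D=\overline\Om$. Represent forms by matrices in an orthonormal basis of currents, and let $X_+$ be the positive part of $X$. With the Frobenius norm and $W(\sigma)=(\sigma-c_0)^2(\sigma-c_1)^2$, put
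\begin{align*}
 \Psi(\theta)&=\|(R(\sigma_\theta^+)-R^\delta-\delta)_+\|_{\rm F}^2+\|(R^\delta-\delta-R(\sigma_\theta^-))_+\|_{\rm F}^2,\\
 \mathcal J(\theta)&=\Psi(\theta)+\alpha\int_\Om\big(\varepsilon|\nabla\sigma_\theta^+|^2+\varepsilon^{-1}W(\sigma_\theta^+)\big).
\end{align*}

\begin{corollary}
For $\alpha>0$ and $0<\varepsilon\le1$, let $\theta_{\alpha,\varepsilon}$ be any stationary point of $\mathcal J$ on $\Theta\cap H^1(\Om)$. Then
\[
 \limsup_{\alpha/\varepsilon\to0}\|\theta_{\alpha,\varepsilon}-\chi_E\|_{L^1(\Om)}\le\omega_E(\delta+2h).
\]
\end{corollary}
\begin{proof}
The function $X\mapsto\|X_+\|^2_{\rm F}$ is $C^1$, convex and nondecreasing, so $\Psi$ is convex by Lemma \ref{lem:convex}. Test the variational inequality with $\theta'\in\Theta\cap H^1(\Om)$. Since $W'$ is bounded on $[c_0,c_1]$,
\[
 \Psi(\theta_{\alpha,\varepsilon})\le\Psi(\theta')+C\alpha\varepsilon\|\nabla\theta'\|^2_{L^2(\Om)}+C\alpha/\varepsilon .
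\]
The map $\Psi$ is $L^1$-continuous on $\Theta$ and vanishes at $\chi_E$, so $\inf\Psi(\theta')=0$. Hence $\Psi(\theta_{\alpha,\varepsilon})\to0$, and eventually $\theta_{\alpha,\varepsilon}\in\K$ at the noise level $\delta+h$.
\end{proof}

\begin{remark}
With exact continuum data, $c_1$ need not be known. Let $E$ be peelable with $|E|>0$, and define $\K(c)$ with $c>c_0$ in place of $c_1$. If $c\ge c_1$, the $\theta$ with $\sigma_\theta^+=\sigma^\dag$ lies in $\K(c)$. The identity $c_0/\sigma_\theta^-=1-(\sigma_\theta^+-c_0)/c$ shows that raising $c$ at fixed $\sigma_\theta^+$ lowers $\sigma_\theta^-$. So for $c<c_1$, a point of $\K(c)$ would give a point of $\K(c_1)$ with $\sigma_\theta^+\le c$, contrary to Theorem \ref{thm:exact}. Thus $c_1$ is the least $c$ for which the problem is feasible.
\end{remark}

\begin{remark}
The results have the following limits. We prove no rate for inclusions with cavities. We do not prove exactness for all sets of finite perimeter, although the bound $|E_k\triangle E|\le\eta_k$ remains valid for them. The semidefinite programs are assumed to be solved exactly, and we give neither a complexity estimate nor numerical experiments.
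\end{remark}

\section{Proofs of the main theorems}\label{sec:proof}

The proofs of Theorems \ref{thm:exact} and \ref{thm:rate} share one idea. The error $\theta-\chi_E$ has a fixed sign in each phase, so the two constraints force its energies in $E$ and in $E^c$ to dominate each other. By duality, a source in one phase can then be cancelled on $\Gamma$ by a source in the other. We show that this is impossible unless the error is small.

\subsection{Auxiliary results}

For $g\in L^2_\diamond(\Gamma)$, let $u_g$ solve $(\sigma^\dag\nabla u_g,\nabla v)=\int_\Gamma gv$ for all $v\in H^1(\Om)$. Put $M=4c_1^2/c_0^2$. For $s\ge0$, let $\F(s)$ be the set of $f\in\Theta$ such that, for both $A=E$ and $A=E^c$,
\begin{equation}\label{eq:dom}
 \int_Af|\nabla u_g|^2\le M\int_{\Om\setminus A}f|\nabla u_g|^2+s\|g\|_{L^2(\Gamma)}^2\qquad\forall g\in L^2_\diamond(\Gamma).
\end{equation}

\begin{lemma}\label{lem:dom}
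If $\theta\in\K$, then $f=|\theta-\chi_E|$ belongs to $\F(C(\delta+h))$.
\end{lemma}
\begin{proof}
Let $u$ be the solution for $\sigma^\dag$ and the current $I$. Choosing $v=u$ in \eqref{eq:R} gives
\[
 R(\sigma_\theta^+)[I]\ge R(\sigma^\dag)[I]-\int_\Om(\sigma_\theta^+-\sigma^\dag)|\nabla u|^2 .
\]
Writing $\ell_I(v)=a_{\sigma^\dag}(u,v)$ in \eqref{eq:R} and completing squares gives
\[
 R(\sigma_\theta^-)[I]\le R(\sigma^\dag)[I]+\int_\Om\Big(\frac1{\sigma_\theta^-}-\frac1{\sigma^\dag}\Big)(\sigma^\dag)^2|\nabla u|^2 .
\]
Now $\theta-\chi_E$ equals $f$ on $E^c$ and $-f$ on $E$. Thus \eqref{eq:noise} and \eqref{eq:K} yield
\begin{equation}\label{eq:domI}
 \int_Ef|\nabla u|^2\le\int_{E^c}f|\nabla u|^2+C\delta|I|^2,\qquad
 \int_{E^c}f|\nabla u|^2\le\frac{c_1^2}{c_0^2}\int_Ef|\nabla u|^2+C\delta|I|^2 .
\end{equation}
This proves the lemma for $h=0$.

For $h>0$ we compare the two models, as in \cite{Hyv}. Partition $\Gamma$ into measurable sets $G_l$, possibly empty, with $G_l$ within distance $h$ of $e_l$. Set $I_l=\int_{G_l}g$. Since $|G_l|\le C|e_l|$, we have $|I|\le C\|g\|_{L^2(\Gamma)}$. For $G_l'=G_l$ or $G_l'=e_l$, \eqref{eq:array} and the trace theorem give
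\[
 \sum_l\int_{G_l'}|v-\bar v_l|^2\le\sum_l\frac1{|e_l|}\int_{G_l'}\int_{e_l}|v(x)-v(y)|^2\le Ch\,|v|_{H^{1/2}(\partial\Om)}^2\le Ch\|\nabla v\|_{L^2(\Om)}^2 .
\]
Therefore
\[
 a_{\sigma^\dag}(u-u_g,v)=\ell_I(v)-\int_\Gamma gv-b(u_g,v)\le Ch^{1/2}\|g\|_{L^2(\Gamma)}\|\nabla v\|_{L^2(\Om)},
\]
and so $\|\nabla(u-u_g)\|_{L^2(\Om)}^2\le Ch\|g\|_{L^2(\Gamma)}^2$. Replacing $u$ by $u_g$ on both sides of \eqref{eq:domI} costs a factor $4$ and an error of this size.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $f\in\F(s)$, let $A$ be $E$ or $E^c$, and let $S\subset A$ be measurable. Put $m=\int_Sf$ and $\Phi_1=f\chi_S\nabla x_1$. Then there is a field $\Phi_2=\sqrt f\,\chi_{\Om\setminus A}\,Y$ with $\|Y\|_{L^2(\Om)}\le\sqrt{Mm}$ such that the solution of
\begin{equation}\label{eq:v}
 (\sigma^\dag\nabla v,\nabla\varphi)=(\Phi_1-\Phi_2,\nabla\varphi)\quad\forall\varphi\in H^1(\Om),\qquad\int_\Gamma v=0,
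\end{equation}
satisfies $\|v\|_{L^2(\Gamma)}\le\sqrt{sm}$ and $\|v\|_{H^1(\Om)}\le C$.
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality and \eqref{eq:dom},
\[
 |(\Phi_1,\nabla u_g)|^2\le m\Big(M\|\sqrt f\,\chi_{\Om\setminus A}\nabla u_g\|_{L^2(\Om)}^2+s\|g\|_{L^2(\Gamma)}^2\Big).
\]
The Hahn--Banach and Riesz theorems provide $Y$ as stated, and $y$ with $\|y\|_{L^2(\Gamma)}\le\sqrt{sm}$, such that $(\Phi_1,\nabla u_g)=(\Phi_2,\nabla u_g)+\int_\Gamma yg$ for all $g$. Taking $\varphi=u_g$ in \eqref{eq:v} gives $\int_\Gamma gv=\int_\Gamma yg$, which proves the first bound. The second is the energy estimate.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}

If $f_n\in\F(s_n)$ and $s_n\to0$, every weak-$*$ limit point of $(f_n)$ lies in $\F(0)$. By Lemma \ref{lem:dom} it therefore suffices to show that each $f\in\F(0)$ vanishes.

Let $\mathcal V$ be the set of $v\in H^1(\Om)$ that vanish on $\Gamma$ and satisfy $(\sigma^\dag\nabla v,\nabla\varphi)=(\Phi,\nabla\varphi)$ for all $\varphi\in H^1(\Om)$, with some $\Phi\in L^2(\Om)^d$ that vanishes a.e.\ on $\{f=0\}$. Let $U$ be the largest open subset of $\Om$ on which $f=0$ a.e.\ and $\nabla v=0$ a.e.\ for every $v\in\mathcal V$. We claim:
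\begin{center}
if a ball $Q\subset\Om$ meets $U$ and $\chi_E$ is a.e.\ constant on $Q\setminus U$, then $Q\subset U$.
\end{center}

Let $A$ be a phase containing $Q\setminus U$ up to a null set, and let $c_A$ be its conductivity. Then $f=0$ a.e.\ on $Q\setminus A$. Also,
\begin{equation}\label{eq:const}
 \sigma^\dag\nabla v=c_A\nabla v\quad\text{a.e.\ in }Q,\qquad\forall v\in\mathcal V,
\end{equation}
because both sides vanish on $U$.

Suppose that $\int_Qf>0$. Choose a ball $q\Subset Q$ with $\int_qf>0$, so small that $(Q\cap U)\setminus\overline q\ne\emptyset$. Lemma \ref{lem:transfer} with $S=q\cap A$ and $s=0$ gives a function $v\in\mathcal V$, and $\Phi_2=0$ in $Q$. By \eqref{eq:const}, $v$ is harmonic in the connected set $Q\setminus\overline q$. Its gradient vanishes on an open part of this set, so $v$ is constant there. Test \eqref{eq:v} with $\varphi\in C_c^\infty(Q)$ equal to $x_1$ near $\overline q$. This gives
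\[
 \int_qf=c_A\int_Q\partial_1v=0,
\]
a contradiction. Hence $f=0$ a.e.\ in $Q$. By \eqref{eq:const}, every $v\in\mathcal V$ is then harmonic in $Q$, and therefore constant there. The claim follows.

The same argument applies to $Q=B_\Gamma$. Extend $f$ and all $v\in\mathcal V$ by zero to the outer half of this ball, which takes the role of $Q\cap U$. The extensions lie in $H^1(B_\Gamma)$, because $v=0$ on $\Gamma$. They solve $c_A\Delta v=\nabla\cdot\Phi$ in $B_\Gamma$, because the test functions need not vanish on $\Gamma$. Thus $B_\Gamma\cap\Om\subset U$.

If $|\Om\setminus U|>0$, peelability and the claim give a ball $Q\subset U$ centered on $\partial U$, which is impossible. So $f=0$ a.e.\ in $\Om$. \qed

\subsection{Proof of Theorem \ref{thm:rate}}

Let $f\in\F(s)$ with $0<s<1$. By Lemma \ref{lem:dom} it suffices to prove $\int_\Om f\le C|\log s|^{-\gamma}$ for small $s$. Put $O=\Om\setminus\overline E$ and $\varrho(x)=\dist(x,E)$, and choose $B_\Gamma$ at a positive distance from $D$. The proof has four steps.

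\medskip\noindent\textbf{Step i.} Propagation of smallness.
Let $p=2d/(d+1)$, and consider concentric balls of radii $r_1<r_2<r_3\le1$. Suppose that $c_0\Delta v=\nabla\cdot\Phi$ in $B_{r_3}$, and that $\|v\|_{L^2(B_{r_3})}+\|\Phi\|_{L^p(B_{r_3})}\le C$. Then
\begin{equation}\label{eq:3b}
 \|v\|_{L^2(B_{r_2})}\le C\big(\|v\|_{L^2(B_{r_1})}+\|\Phi\|_{L^p(B_{r_3})}\big)^\tau,\qquad\tau=\frac{\log(r_3/r_2)}{\log(r_3/r_1)} .
\end{equation}
Indeed, for harmonic $w$ the expansion in spherical harmonics shows that $\log\|w\|_{L^2(B_r)}$ is convex in $\log r$. In general we subtract the Newtonian potential of $c_0^{-1}\nabla\cdot(\Phi\chi_{B_{r_3}})$. By Young's inequality, its $L^2(B_{r_3})$ norm is at most $C\|\Phi\|_{L^p(B_{r_3})}$.

We also use the interior H\"older stability of the Cauchy problem \cite{ARRV}, in the following form. Let $w$ be harmonic in $B_\Gamma\cap\Om$, with $H^1$ norm at most $1$ and zero normal derivative on $B_\Gamma\cap\Gamma$. Then $\|w\|_{L^2(B)}\le C\|w\|^c_{L^2(B_\Gamma\cap\Gamma)}$ for each fixed ball $B\Subset B_\Gamma\cap\Om$.

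Now let $G\subset O$ be a connected open set containing $B_\Gamma\cap\Om$, and let $K\subset G$ be compact. Since $f=0$ near $\Gamma$, the Cauchy estimate and a finite chain of balls give, for every $v$ from Lemma \ref{lem:transfer},
\begin{equation}\label{eq:chain}
 \|v\|_{L^2(K)}\le C\big(s^{1/2}+\|\Phi_1-\Phi_2\|_{L^p(G)}\big)^c ,
\end{equation}
with constants depending on $G$ and $K$.

\medskip\noindent\textbf{Step ii.} Chains of balls approaching $E$.
Since $E$ is Lipschitz, there are $a\in(0,1)$ and $\lambda_0\in(0,1]$, with $3\lambda_0<\dist(D,\partial\Om\cup B_\Gamma)$, that have the following property. Each $x\in O$ with $\varrho(x)\le\lambda_0$ has a unit vector $\nu$ such that
\[
 B(x+\lambda\nu,a\lambda)\subset O\qquad\text{for }0<\lambda\le\lambda_0 .
\]
If $\partial E$ is $C^1$ or the components of $E$ are convex, every $a<1$ is possible for small $\lambda_0$.

Choose $0<a_1<a_2<a_3<a$ and $\mu\in(0,1)$ with $1-\mu+a_1\mu\le a_2$. Put
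\[
 \lambda_j=\lambda_0\mu^j,\qquad B_j^i=B(x+\lambda_j\nu,a_i\lambda_j),\qquad
 \tau=\frac{\log(a_3/a_2)}{\log(a_3/a_1)},\qquad\beta=\frac{\log\tau}{\log\mu}.
\]
Then $B_{j+1}^1\subset B_j^2$ and $\tau^j=(\lambda_j/\lambda_0)^\beta$. The ball $B_j^3$ has distance at least $(a-a_3)\lambda_j$ from $E$, and at least $(1-a_3)\lambda_j$ from $x$.

The choice $a_i=ia/4$, $\mu=1-a/4$ is always admissible. If $a$ may be close to one, we take $\mu$ small and $(a_1,a_2,a_3)=(1/2,\,1-\mu/2,\,1-\mu/4)$. Then $\tau\ge\mu/4$, so $\beta\le1+\log4/\log(1/\mu)$, which is as close to one as we wish. It thus suffices to prove the theorem for every $\gamma<1/\beta$.

All the balls $B_0^1$ lie in one compact set $K\subset O$. As $O$ is connected, we can fix a connected open set $G\subset O$ that contains $K$ and $B_\Gamma\cap\Om$ and has positive distance from $E$. Put $t_0=\min(\lambda_0,\dist(G,E)/2)$. For $x\in O$ with $\varrho(x)<t_0$, let $J$ be the least index with $\lambda_J\le\varrho(x)/6$. Then $\lambda_J\ge\mu\varrho(x)/6$, and $B(x,3\lambda_J)\subset O\cap\{\varrho\ge\varrho(x)/2\}$.

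\medskip\noindent\textbf{Step iii.} The error outside $E$.
We prove that
\begin{equation}\label{eq:out}
 \int_{\{\varrho\ge t\}}f\le Ct^{-d}s^{ct^\beta},\qquad0<t\le1 .
\end{equation}
Let $q=B(x,r)$ with $r\le1$ and $3q\Subset O$, and take $v$ from Lemma \ref{lem:transfer} with $S=q$. Since $\Phi_2$ vanishes outside $E$, $v$ is harmonic in $O\setminus\overline q$. Test \eqref{eq:v} with $\varphi(y)=(y_1-x_1)\psi(y)$, where $\psi\in C_c^\infty(3q)$ is a standard cutoff equal to one on $2q$. As $|\Delta\varphi|\le C/r$ and $d\ge2$,
\begin{equation}\label{eq:moment}
 \int_qf=-c_0\int_\Om v\Delta\varphi\le C\|v\|_{L^2(3q\setminus2q)} .
\end{equation}
Cover the compact set $D\cap\{\varrho\ge t_0\}$ by finitely many such balls, away from $B_\Gamma$. For each of them apply \eqref{eq:chain} in the connected set $O\setminus\overline q$. This gives $\int_{\{\varrho\ge t_0\}}f\le Cs^c$.

If $0<\varrho(x)<t_0$, take $r=(1-a_3)\lambda_J/4$. Then $q$ misses $G$ and the balls $B_j^3$, $j\le J$. Put $m_j=\|v\|_{L^2(B_j^1)}$. By \eqref{eq:chain} and \eqref{eq:3b}, $m_0\le Cs^c$ and $m_{j+1}\le Cm_j^\tau$. Hence
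\[
 m_J\le Cs^{c\tau^J}\le Cs^{c\varrho(x)^\beta}.
\]
The shell $\{r<|y-x|<3\lambda_J\}$ is connected and has a fixed shape. It contains $B_J^1$ and the closure of $3q\setminus2q$. A bounded number of further uses of \eqref{eq:3b}, together with \eqref{eq:moment}, gives $\int_qf\le Cs^{c\varrho(x)^\beta}$. Since $r\ge c\varrho(x)$, at most $Ct^{-d}$ such balls cover $\{t\le\varrho<t_0\}$. This proves \eqref{eq:out}.

\medskip\noindent\textbf{Step iv.} The error inside $E$.
Put $m=\int_Ef$, and take $v$ from Lemma \ref{lem:transfer} with $S=A=E$. In $O$ it solves $c_0\Delta v=-\nabla\cdot\Phi_2$. H\"older's inequality and \eqref{eq:out} give
\begin{equation}\label{eq:phi}
 \|\Phi_2\|_{L^p(\{\varrho\ge t\})}\le\|Y\|_{L^2(\Om)}\Big(\int_{\{\varrho\ge t\}}f\Big)^{1/(2d)}\le Ct^{-1/2}s^{ct^\beta}.
\end{equation}
Along the chain of Step ii we therefore have $m_0\le Cs^c$ and
\[
 m_{j+1}\le C\big(m_j+\lambda_j^{-1/2}s^{c\tau^j}\big)^\tau .
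\]
Since $\tau<1$, induction gives $m_j\le C\lambda_j^{-1/2}s^{c\tau^j}$, with $C$ independent of $j$. A bounded number of further steps inside $B(x,3\lambda_J)$ yields $\|v\|_{L^2(B(x,\lambda_J))}\le C\varrho(x)^{-1/2}s^{c\varrho(x)^\beta}$. For $2t<t_0$, we cover the layer $\Sigma=\{t\le\varrho\le2t\}$ by such balls and obtain
\begin{equation}\label{eq:layer}
 \|v\|_{L^2(\Sigma)}\le Ct^{-d}s^{ct^\beta}.
\end{equation}

Let $N=\{\varrho<3t\}$, and let $w\in x_1+H_0^1(N)$ solve $\nabla\cdot(\sigma^\dag\nabla w)=0$ in $N$. For $\varphi\in H_0^1(N)$,
\[
 \int_N\sigma^\dag\nabla(w-x_1)\cdot\nabla\varphi=(c_1-c_0)\int_{N\setminus E}\partial_1\varphi .
\]
Since $|N\setminus E|\le Ct$, it follows that
\begin{equation}\label{eq:w}
 \|\nabla(w-x_1)\|_{L^2(N)}+\|\nabla w\|_{L^2(N\setminus E)}\le C\sqrt t .
\end{equation}
Also $|w|\le C$ by the maximum principle. Choose a smooth cutoff $\psi$ that equals one on $\{\varrho\le t\}$, is supported in $\{\varrho<2t\}$, and satisfies $t|\nabla\psi|+t^2|\Delta\psi|\le C$. Test \eqref{eq:v} with $\psi w$, and subtract the equation for $w$ tested with $\psi v$. After an integration by parts,
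\[
 \int_Ef\,\partial_1w=(\Phi_2,\psi\nabla w)+(\Phi_2,w\nabla\psi)-c_0\int_\Sigma v\,(w\Delta\psi+2\nabla w\cdot\nabla\psi).
\]
By \eqref{eq:w}, the left side is at least $m-C\sqrt{mt}$. By \eqref{eq:w} and $\|Y\|_{L^2(\Om)}\le\sqrt{Mm}$, the first term on the right is at most $C\sqrt{mt}$. By \eqref{eq:phi} and \eqref{eq:layer}, the other two are at most $Ct^{-d-2}s^{ct^\beta}$. We absorb $\sqrt{mt}$ by Young's inequality, and add \eqref{eq:out} and $|\{0<\varrho<t\}|\le Ct$. The result is
\[
 \int_\Om f\le Ct+Ct^{-d-2}s^{ct^\beta}.
\]
Take $t=|\log s|^{-\gamma}$ with $\gamma<1/\beta$. Then $s^{ct^\beta}=\exp(-c|\log s|^{1-\gamma\beta})$ decays faster than any power of $t$, which completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:afem}}\label{sec:pfafem}

\noindent\textbf{Step i.} The guaranteed bound.
By Lemma \ref{lem:outer}, the elementwise mean of $\chi_E$ lies in $\K_k$, so $\K_k$ is nonempty. Since $E_k$ is a union of elements, \eqref{eq:affine} shows that the $L^1$ distance from this mean to $\chi_{E_k}$ is exactly $|E\triangle E_k|$. Hence $|E\triangle E_k|\le\eta_k$.

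\medskip\noindent\textbf{Step ii.} The indicators vanish.
For $w\in V_\cT^-$, the residuals $J_F^-$ formed from $w$ have zero mean on each face. By scaling,
\begin{equation}\label{eq:jump}
 \sum_Fh_F^{-1}\|J_F^-\|_{L^2(F)}^2\le C\|\nabla_\cT w\|_{L^2(\Om)}^2 .
\end{equation}
Let $Pw\in V_\cT^+$ be obtained by averaging the values of $w$ at each vertex. The standard estimates for this operator \cite{KP}, with a scaled trace inequality, give $\|\nabla Pw\|_{L^2(\Om)}\le C\|\nabla_\cT w\|_{L^2(\Om)}$ and
\begin{equation}\label{eq:avg}
 \|w-Pw\|^2_{L^2(\Om)}\le C\sum_Fh_F\|J_F^-\|_{L^2(F)}^2,\qquad
 \|w-Pw\|^2_{L^2(\partial\Om)}\le C\sum_F\|J_F^-\|_{L^2(F)}^2 .
\end{equation}
In particular, $|\ell_I(w)|\le C|I|\,\|\nabla_\cT w\|_{L^2(\Om)}$. So the energies of $u^+$ and $u^-$ are bounded uniformly in $\theta$ and $\cT$. By \eqref{eq:jump} and scaling for $J_F^+$,
\[
 \sum_{T\in\cT_k}h_T^{-2}\xi_k^2(T)\le C .
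\]

We now argue as in \cite{Sie}. Fix $t>0$. Only finitely many descendants of $\cT_0$ have $h_T\ge t$, and each is marked at most once. For large $k$, all marked elements thus have $h_T<t$, and so $\max_T\xi_k(T)\le Ct$. Hence $\max_T\xi_k(T)\to0$. The elements with $h_T<t$ contribute at most $Ct^2$ to $\xi_k^2:=\sum_T\xi_k^2(T)$, and the number of the others is bounded in $k$. As $t$ is arbitrary, $\xi_k\to0$.

\medskip\noindent\textbf{Step iii.} Limit points lie in $\K$.
Let a subsequence of $(\theta_k)$ converge weakly-$*$ to $\theta\in\Theta$; the argument for $(\vartheta_k)$ is identical. Fix $I$, and let $u_k^\pm$ be the corresponding discrete solutions.

For $\varphi\in C^\infty(\overline\Om)$ with nodal interpolant $\varphi_k$, Galerkin orthogonality and elementwise integration by parts give
\[
 |a_{\theta_k}^+(u_k^+,\varphi)-\ell_I(\varphi)|=\Big|\sum_F\int_FJ_F^+(\varphi-\varphi_k)\Big|\le C_\varphi\,\xi_k\to0 .
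\]
Therefore
\[
 (R^\delta+\delta)[I]\ge a^+_{\theta_k}(u_k^+,u_k^+)\ge2a^+_{\theta_k}(u_k^+,\varphi)-a^+_{\theta_k}(\varphi,\varphi)\longrightarrow2\ell_I(\varphi)-a_{\sigma_\theta^+}(\varphi,\varphi).
\]
Taking the supremum over $\varphi$ proves $R(\sigma_\theta^+)\le R^\delta+\delta$.

Next normalize $w_k=u_k^-$ so that $Pw_k$ has zero mean. Along a further subsequence, $Pw_k\rightharpoonup w$ in $H^1(\Om)$. By \eqref{eq:jump} and the Cauchy--Schwarz inequality, $\sum_F\|J_F^-\|_{L^2(F)}^2\le C\xi_k$. With \eqref{eq:avg} and the compactness of the trace, we get $w_k\to w$ in $L^2(\Om)$ and $\Pi w_k\to w$ in $L^2(\partial\Om)$. For $\psi\in C_c^\infty(\Om)^d$ with face means $\psi_F$,
\[
 |(\nabla_{\cT_k}w_k,\psi)+(w_k,\nabla\cdot\psi)|=\Big|\sum_{F\text{ interior}}\int_F[w_k](\psi-\psi_F)\cdot n\Big|\le C_\psi\,\xi_k .
\]
Hence $\nabla_{\cT_k}w_k\rightharpoonup\nabla w$ in $L^2(\Om)^d$. Put $j=\sigma_\theta^-\nabla w$. Since $1/\sigma^-_{\theta_k}$ converges weakly-$*$ to $1/\sigma_\theta^-$,
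\[
 \int_\Om\sigma^-_{\theta_k}|\nabla_{\cT_k}w_k|^2\ge\int_\Om\Big(2j\cdot\nabla_{\cT_k}w_k-\frac{|j|^2}{\sigma^-_{\theta_k}}\Big)\longrightarrow\int_\Om\sigma_\theta^-|\nabla w|^2 .
\]
It follows that
\[
 (R^\delta-\delta)[I]\le\limsup_k\big(2\ell_I(w_k)-a^-_{\theta_k}(w_k,w_k)\big)\le2\ell_I(w)-a_{\sigma_\theta^-}(w,w)\le R(\sigma_\theta^-)[I].
\]
Thus $\theta\in\K$.

\medskip\noindent\textbf{Step iv.} Conclusion.
By \eqref{eq:affine}, the $L^1$ distance to $\chi_E$ is weakly-$*$ continuous on $\Theta$. Step iii therefore shows that the upper limits of $\|\theta_k-\chi_E\|_{L^1(\Om)}$ and $\|\vartheta_k-\chi_E\|_{L^1(\Om)}$ are at most $\omega_E(\delta+h)$. Since $|\chi_{E_k}-\chi_E|\le2|\theta_k-\chi_E|$ pointwise,
\[
 \eta_k\le\|\vartheta_k-\chi_E\|_{L^1(\Om)}+2\|\theta_k-\chi_E\|_{L^1(\Om)},
\]
and the theorem follows. \qed

\appendix
\section{Proof of Lemma \ref{lem:peel}}\label{app:peel}

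Take $B_\Gamma$ disjoint from $\overline E$, and let $U$ be as in the definition.

(a) The connected set $\Om\setminus Z$ meets $U$ but is not contained in $U$, so it meets $\partial U$. If some point of $\partial U\cap(\Om\setminus Z)$ is not on $\partial E$, a small ball around it will do. Otherwise take any such point, and a neighborhood in $\Om\setminus Z$ that the graph divides into two connected open parts. Neither part meets $\partial U$, so each is contained in $U$ or disjoint from it. The graph is a nowhere dense null set, so at least one part lies in $U$. In a small ball around the point, the complement of $U$ therefore lies in one phase up to a null set.

(b) If the connected open set $\Om\setminus E$ is not contained in $U$, it contains a point of $\partial U$, and a small ball around this point misses $E$. Otherwise $\Om\setminus U\subset E$, and any small ball centered on $\partial U\cap\Om$ will do. \qed

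\section{Proof of Proposition \ref{prop:lower}}\label{app:lower}

After a translation, let $B=B(0,2r)\Subset\Om\cap D$. Let $\phi$ be the polar angle in the $(x_1,x_2)$ plane. Fix a smooth function $\psi\not\equiv0$ on the unit sphere that depends only on $x_1^2+x_2^2$ and vanishes where this quantity is small. For large $n$, set
\[
 E_n=\Big\{x:\ |x|<r\Big(1+\frac{\psi(x/|x|)\cos n\phi}{n\log n}\Big)\Big\}\subset\tfrac34B,
\]
and let $E_n'$ be its rotation by $\pi/n$ in $\phi$. The $C^1$ convergence and the lower bound on $|E_n\triangle E_n'|$ are immediate.

Let $\Lambda$, $\Lambda'$ and $\Lambda_0$ be the Dirichlet-to-Neumann maps on $\partial B$ for $\sigma_n$, $\sigma_n'$ and $c_0$. Let $H$ be the harmonic extension, and let $u$ be the $\sigma_n$-harmonic extension of $g$. Then $\langle(\Lambda-\Lambda_0)g,g'\rangle=(c_1-c_0)\int_{E_n}\nabla u\cdot\nabla Hg'$, and $\|\nabla(u-Hg)\|_{L^2(B)}\le C\|\nabla Hg\|_{L^2(E_n)}$. Hence
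\[
 |\langle(\Lambda-\Lambda_0)g,g'\rangle|\le C\|\nabla Hg\|_{L^2(\frac34B)}\|\nabla Hg'\|_{L^2(\frac34B)},
\]
and likewise for $\Lambda'$. If $g$ contains only spherical harmonics of degree at least $n/2$, then $\|\nabla Hg\|_{L^2(\frac34B)}\le(3/4)^{n/2}\|\nabla Hg\|_{L^2(B)}$.

Spherical harmonics of lower degree contain only angular frequencies of modulus less than $n/2$. Both $\Lambda$ and $\Lambda'$ commute with the rotation by $2\pi/n$, so they do not couple two different such frequencies. They are conjugate by a rotation, so their forms agree on each single frequency. Thus the two forms coincide on degrees less than $n/2$. Altogether,
\[
 |\langle(\Lambda-\Lambda')g,g\rangle|\le C(3/4)^{n/2}\langle\Lambda g,g\rangle\qquad\text{for all }g .
\]
In \eqref{eq:R}, maximize first over the values of $v$ inside $B$. This gives $|R(\sigma_n)[I]-R(\sigma_n')[I]|\le C(3/4)^{n/2}R(\sigma_n)[I]$. Finally, $R(\sigma_n)[I]\le C|I|^2$ by the trace inequality. \qed

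\end{document}
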